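\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}
\newcommand{\Rr}{\mathcal R}
\newcommand{\Hh}{\mathcal H}
\newcommand{\e}{\varepsilon}

\title[Bounded isotropic media cannot cloak]{Bounded isotropic media cannot cloak: an inverse problem for the magnetic Schr\"odinger operator with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35R30, 35J25, 35P20}
\keywords{Calder\'on problem, invisibility, measurable coefficients, partial data, singular values}

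\begin{document}

\begin{abstract}
Uniqueness in Calder\'on's problem has recently been shown to fail for bounded measurable isotropic conductivities in dimensions $n\ge3$. We prove that such media nevertheless cannot make anything invisible. If one of them has the Dirichlet to Neumann map of empty space, or of any Lipschitz isotropic medium, then it contains no obstacle and conceals no set of positive measure. A concealed region forces the singular values of the difference of the two maps to be at least $\exp(-Ck^{1/(n-1)})$, and this order is optimal. The result holds for magnetic Schr\"odinger operators on all conformally transversally anisotropic manifolds. It follows from a sharp inequality, valid for every bounded measurable metric, between a conformal volume and the decay rate of partial boundary data. No unique continuation is used.
\end{abstract}
\maketitle

\section{Introduction and statement of the main result}

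This article asks what boundary measurements still reveal when the leading coefficients of a magnetic Schr\"odinger operator are only bounded and measurable. We begin with the geometry and the class of media.

Let $n\ge3$, let $(N,g_0)$ be a smooth closed Riemannian manifold of dimension $n-1$, and put
\[
Z=[0,T]\times N,\qquad \tilde g=dx_1^2+g_0 .
\]
Points are written $x=(x_1,x')$. Volumes $\Vol$, distances and Sobolev norms refer to $\tilde g$. By $M$ we denote either $Z$ or a compact domain with smooth boundary in the interior of $Z$. Up to a conformal factor, the second case contains all smooth bounded Euclidean domains and all conformally transversally anisotropic manifolds, in particular the admissible manifolds of \cite{DKSU,Bha}.

\begin{definition}
A \textbf{medium} on $M$ consists of
\begin{enumerate}
\item an obstacle $D$, which is a possibly empty Lipschitz open set with $\overline D\subset M^{\rm int}$, each component of $\partial D$ being labelled Dirichlet or Neumann;
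\item a measurable metric $g$ on $\Omega=M^{\rm int}\setminus\overline D$ with $C^{-1}\tilde g\le g\le C\tilde g$;
\item a complex $1$-form $B$ and a complex function $q$, both in $L^\infty(\Omega)$.
\end{enumerate}
It is \textbf{isotropic} if $g=c\tilde g$ for a scalar function $c$. It is \textbf{regular} if, in addition, $c$ is Lipschitz and $D=\emptyset$.
\end{definition}

Write $d_Bu=du+iuB$. The operator $\mathcal L_{B,q}=d_{\overline B}^*d_B+q$ is given by the bilinear form
\[
Q(u,v)=\int_\Omega\big(\langle d_Bu,d_{-B}v\rangle_g+quv\big)\,dV_g
\]
on the space $\mathcal V$ of functions in $H^1(\Omega)$ that vanish on the Dirichlet part of $\partial D$. A \emph{solution} is a function $u\in\mathcal V$ with $Q(u,v)=0$ for all $v\in\mathcal V$ vanishing on $\partial M$. We always assume that the only solution vanishing on $\partial M$ is $0$. The Dirichlet to Neumann map $\Lambda:H^{1/2}(\partial M)\to H^{-1/2}(\partial M)$ is then defined by
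\[
\langle\Lambda(u|_{\partial M}),v|_{\partial M}\rangle=Q(u,v),\qquad u\text{ a solution},\ v\in\mathcal V .
\]
In a Euclidean domain the isotropic media include $\dv(\gamma\nabla u)+k^2\varrho u=0$ for all $\gamma,\varrho\in L^\infty$ with $\gamma$ bounded below by a positive constant.

Unique continuation fails in this class, so part of $\Omega$ may be out of reach of the solutions even when there is no obstacle.

\begin{definition}
Let $(u_m)$ be an $H^1$-dense sequence of solutions. The \textbf{hidden set} $E\subset\Omega$ consists of the points at which the vectors $(u_m(x),du_m(x))$ do not span $\mathbb C\oplus(T_x^*M\otimes\mathbb C)$. The \textbf{visible volume} of the medium is
\[
\E=\int_{\Omega\setminus E}|dx_1|_g^n\,dV_g .
\]
\end{definition}

Up to null sets, $E$ does not depend on the sequence, and it contains every set on which all solutions are constant. The density $|dx_1|_g^n\,dV_g$ is conformally invariant. Hence
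\begin{equation}\label{iso}
\E=\Vol(M)-\Vol(D\cup E)\qquad\text{for isotropic media.}
\end{equation}
For a bounded operator $S$ between Hilbert spaces let $s_k(S)=\inf\{\|S|_Y\|:\operatorname{codim}Y<k\}$ be its singular values. Our main result is the following.

\begin{theorem}\label{main}
Let $M\subset Z^{\rm int}$ carry two media, the first regular and the second arbitrary. If $\E_2<\Vol(M)$, then there is $C>0$ such that
\begin{equation}\label{visible}
s_k(\Lambda_2-\Lambda_1)\ge\exp\big(-Ck^{1/(n-1)}\big)\qquad\text{for all }k\ge1 .
\end{equation}
In particular, $\Lambda_1=\Lambda_2$ implies $\E_2\ge\Vol(M)$.
\end{theorem}

The power of $k$ is optimal, as separation of variables shows for a ball containing a concentric obstacle. By \eqref{iso}, the bound \eqref{visible} holds for every isotropic medium that has an obstacle or a hidden set of positive measure.

\begin{corollary}[No isotropic cloak]\label{nocloak}
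Let $M\subset Z^{\rm int}$, let the first medium be regular and the second isotropic. Suppose that $\Lambda_2-\Lambda_1$ is zero, or has finite rank. Then $D_2=\emptyset$ and $E_2$ is null. Moreover, on every set of positive measure there are arbitrarily small changes of the conductivity of the second medium, and also of its electric potential, that change $\Lambda_2$.
\end{corollary}

\begin{corollary}[Detection of anisotropy]\label{aniso}
Let $M\subset Z^{\rm int}$, let the first medium be regular, and let $\Lambda_1=\Lambda_2$.
\begin{enumerate}
\item If the ratio of the extreme eigenvalues of $g_2$ relative to $\tilde g$ is at most $K$ almost everywhere, then
$\Vol(D_2\cup E_2)\le(1-K^{-(n-1)/2})\Vol(M)$.
\item Let the media be conductivities $\gamma_j\mathsf A_j$ in a Euclidean domain. Here $\mathsf A_j$ are constant positive definite matrices, $\gamma_1$ is Lipschitz and $\gamma_2$ is measurable. Then $\mathsf A_2$ is a multiple of $\mathsf A_1$.
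\end{enumerate}
\end{corollary}

These statements come from a theorem on partial data. Take $M=Z$, and let $\Gamma_D=\{T\}\times N$ and $\Gamma_N=\{0\}\times N$ be the two faces determined by the weight $x_1$. Define
\[
\T:H^{1/2}(\Gamma_D)\to H^{-1/2}(\Gamma_N),\qquad \T f=(\Lambda f)|_{\Gamma_N},
\]
where $f$ is extended by zero to $\Gamma_N$. The decay rate of these data is
\[
\Rr(\T)=\frac n{n-1}\liminf_{d\to\infty}\ d^{-\frac n{n-1}}\sum_{k=1}^d\log\frac1{s_k(\T)} .
\]
Let $\omega$ be $(2\pi)^{1-n}$ times the volume of the unit ball of $\mathbb R^{n-1}$.

\begin{theorem}\label{cylinder}
Every medium on $Z$ satisfies $0<\Rr(\T)\le\infty$ and
\begin{equation}\label{ineq}
\E\ \ge\ \frac{T^n}{\omega\,\Rr(\T)^{n-1}} .
\end{equation}
For regular media both sides are equal to $\Vol(Z)$.
\end{theorem}

For isotropic media, \eqref{iso} turns \eqref{ineq} into an upper bound for $\Vol(D\cup E)$. The bound is computed from the data alone, with no knowledge of the coefficients or of their contrast.

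We now describe earlier work. Calder\'on \cite{Cal} posed his problem for bounded measurable conductivities. For $n\ge3$, uniqueness was proved for smooth conductivities by Sylvester and Uhlmann \cite{SU} and for Lipschitz ones by Caro and Rogers \cite{CR}. On admissible manifolds, magnetic and electric potentials were recovered from full data in \cite{DKSU,KU}. Bhattacharyya \cite{Bha}, building on \cite{KSU,KS,Chu}, recovered them from data on neighbourhoods of the two faces determined by $x_1$. When the faces are disjoint, as in Theorem \ref{cylinder}, Daud\'e, Kamran and Nicoleau \cite{DKN} found smooth counterexamples to uniqueness.

Two developments of 2026 changed the subject. First, the smooth anisotropic problem was solved from an arbitrary boundary patch in \cite{OA1}. C\^arstea, Feizmohammadi, Krupchyk and Uhlmann \cite{CFKU} extended this to magnetic Schr\"odinger operators. Second, uniqueness was disproved in Calder\'on's own class. Distinct bounded measurable isotropic conductivities with equal Dirichlet to Neumann maps were constructed in \cite{OA2} for $n=3$. Chen, Jiang, Liu and Tao \cite{CJLT} obtained such pairs for all $n\ge3$, even in $W^{1,p}$ with $p<2$.

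Perfect cloaks were constructed by Greenleaf, Lassas and Uhlmann \cite{GLU} from degenerate anisotropic materials. Isotropic materials give approximate cloaks, through homogenization \cite{GKLU} or through coatings that cancel finitely many polarization tensors \cite{AKLL}. The customary reason why they cannot give perfect ones is uniqueness in Calder\'on's problem. In the plane that uniqueness holds for measurable conductivities, by Astala and P\"aiv\"arinta \cite{AP}; see also \cite{ALP}. For $n\ge3$ it is now known to be false, and Corollary \ref{nocloak} shows that the conclusion survives. We know of no earlier result excluding such cloaks. The known size estimates for inclusions, such as \cite{ARS}, assume a known regular background and rest on unique continuation.

We do not prove that the second medium in Corollary \ref{nocloak} is gauge equivalent to the first. We do not know whether this holds for all bounded measurable isotropic media.

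The proof counts solutions. An isotropic medium is almost constant near almost every point. At high frequency it therefore transmits no more independent solutions per unit area than empty space does, and a hidden region transmits almost none. Dimension counts by determinants of nested energy forms go back to Colding and Minicozzi \cite{CM} and to Li and Wang \cite{LW}. Iterated Caccioppoli inequalities were used to bound singular values by Babu\v ska and Lipton \cite{BL}. For holomorphic functions of one variable, the relation between such decay rates and capacity is classical \cite{Wid}. Here we need the exact constant for measurable coefficients, with the hidden set removed, and a matching bound for regular media.

In Section \ref{sec2} we construct solutions for regular media and bound $s_k(\T)$ from below. Section \ref{sec3} contains local estimates for rough media. In Section \ref{sec4} we count the solutions that cross a thin layer, and in Section \ref{sec5} we deduce Theorem \ref{cylinder}. Theorem \ref{main} and its corollaries are proved in Section \ref{sec6}. Until then $M=Z$.

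\section{Carleman estimate and construction of solutions}\label{sec2}

Let $(\psi_k)_{k\ge1}$ be a real orthonormal basis of $L^2(N)$ with $-\Delta_{g_0}\psi_k=\lambda_k^2\psi_k$ and $0=\lambda_1\le\lambda_2\le\cdots$. Write $|N|$ for the volume of $N$. Weyl's law states that
\begin{equation}\label{weyl}
\lambda_k=(1+o(1))\big(k/\omega|N|\big)^{1/(n-1)} .
\end{equation}
As in \cite{KSU,DKSU}, we use a convexified linear weight $\phi=\tau x_1+\kappa x_1^2/2$. Put
\[
\|u\|_\phi=\|e^{-\phi}u\|_{L^2},\qquad \|u\|_{1,\phi}=\|du\|_\phi+\tau\|u\|_\phi .
\]

\begin{lemma}\label{inverse}
Let $\kappa\ge1$ and $\tau\ge\kappa\max(1,T)$. To a function $F_0$ and a $1$-form $F$ in $L^2(Z)$ one can assign linearly a function $u=G(F_0,F)\in H^1(Z)$ such that $u=0$ on $\Gamma_N$,
\begin{equation}\label{Gbound}
\|u\|_{1,\phi}\le C\kappa^{-1/2}\big(\|F_0\|_\phi+\tau\|F\|_\phi\big),
\end{equation}
with $C$ independent of $\kappa$ and $\tau$, and
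\begin{equation}\label{Geq}
\int_Z\big(\langle du+F,dv\rangle_{\tilde g}-F_0v\big)\,dV_{\tilde g}=0 .
\end{equation}
Here $v\in H^1(Z)$ is any function that vanishes on $\Gamma_D$ and whose trace on $\Gamma_N$ lies in $\operatorname{span}\{\psi_k:\lambda_k\le\tau\}$.
\end{lemma}

\begin{proof}
Fix a mode $\psi=\psi_k$ with $\lambda=\lambda_k$, and write $t=x_1$. Let $f_0(t)$ and $f_1(t)$ be the $\psi$-coefficients of $F_0$ and of the $dx_1$ component of $F$. Let $f_2(t)$ be the coefficient of the tangential part of $F$ along $d\psi/\lambda$, with $f_2=0$ if $\lambda=0$. The forms $d\psi_k/\lambda_k$ are orthonormal. By Bessel's inequality it suffices to solve, with the bound corresponding to \eqref{Gbound},
\[
-(u'+f_1)'+\lambda^2u=f_0-\lambda f_2,\qquad u(0)=0,\qquad (u'+f_1)(0)=0\ \text{ if }\lambda\le\tau .
\]

Let $w'+\lambda w=\lambda f_1+\lambda f_2-f_0$ with $w(0)=0$, and put $H=w-f_1$. Since $\phi'\ge\tau$, Young's inequality gives $\|w\|_\phi\le(\lambda+\tau)^{-1}\|\lambda f_1+\lambda f_2-f_0\|_\phi$. Hence
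\begin{equation}\label{H}
\tau\|H\|_\phi\le2\big(\|f_0\|_\phi+\tau\|f_1\|_\phi+\tau\|f_2\|_\phi\big).
\end{equation}
Let $t_\lambda$ be the minimum point of $\Phi(t)=\phi(t)-\lambda t$ on $[0,T]$, and set
\[
y(t)=\int_{t_\lambda}^te^{\lambda(t-s)}H(s)\,ds,\qquad u(t)=y(t)-y(0)e^{-\lambda t}.
\]
Then $y'+f_1=w+\lambda y$, so $u$ solves the equation and $u(0)=0$. If $\lambda\le\tau$, then $t_\lambda=0$, so $u=y$ and $(u'+f_1)(0)=0$.

The kernel taking $e^{-\phi}H$ to $e^{-\phi}y$ has modulus $e^{\Phi(s)-\Phi(t)}$, with $s$ between $t_\lambda$ and $t$. This is at most $e^{-\kappa(t-s)^2/2}$. Therefore $\|y\|_\phi\le C\kappa^{-1/2}\|H\|_\phi$ and $|y(0)|\le C\|H\|_\phi$. Also $\|e^{-\lambda t}\|_\phi\le(\lambda+\tau)^{-1/2}$ and $y'=\lambda y+H$. For $\lambda\le3\tau$ we obtain
\[
(\lambda+\tau)\|u\|_\phi+\|u'\|_\phi\le C\kappa^{-1/2}\tau\|H\|_\phi .
\]
For $\lambda>3\tau$ we have $\Phi'\le-\lambda/3$, and the kernel is at most $e^{-\lambda|t-s|/3}$. Then $\lambda\|y\|_\phi+\lambda^{1/2}|y(0)|\le C\|H\|_\phi$, and the same left side is at most $C\|H\|_\phi$. In both cases \eqref{H} finishes the proof.
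\end{proof}

\begin{proposition}\label{lower}
For a regular medium on $Z$ there is $c_0>0$ such that
\[
s_k(\T)\ge c_0(1+\lambda_k)^{-3/2}e^{-T\lambda_k},\qquad k\ge1 .
\]
\end{proposition}

\begin{proof}
Let $\gamma=c^{(n-2)/2}$. Since $\gamma$ is Lipschitz,
\[
Q(u,v/\gamma)=\int_Z\big(\langle du+iuB,dv\rangle_{\tilde g}-F_0(u)v\big)\,dV_{\tilde g},
\]
where $F_0$ is linear and $|F_0(u)|\le C(|u|+|du|)$. By \eqref{Gbound} we can fix $\kappa$ so that $u\mapsto G(F_0(u),iuB)$ has norm at most $1/2$ for $\|\cdot\|_{1,\phi}$ whenever $\tau\ge\tau_0=\kappa\max(1,T)$.

For a vector $\alpha=(\alpha_k)_{\lambda_k\le\tau}$ let
\[
u_0=\sum_{\lambda_k\le\tau}\alpha_k\frac{\sinh(\lambda_kx_1)}{\lambda_k}\psi_k ,
\]
where the quotient means $x_1$ if $\lambda_k=0$. Then $\|u_0\|_{1,\phi}\le C\tau|\alpha|$. Solve $u=u_0+G(F_0(u),iuB)$ by a Neumann series. By \eqref{Geq}, $u$ is a solution vanishing on $\Gamma_N$. Its trace $f$ on $\Gamma_D$ satisfies
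\[
\|f\|_{H^{1/2}}\le C\tau e^{T\tau}|\alpha|,\qquad \langle\T f,\psi_k/\gamma\rangle=-\alpha_k\quad(\lambda_k\le\tau).
\]
Pairing $\T f$ with $\sum\overline{\alpha_k}\psi_k/\gamma$ gives $|\alpha|\le C\tau^{1/2}\|\T f\|_{H^{-1/2}}$. Thus $\alpha\mapsto f$ is injective, and $\|\T f\|\ge C^{-1}\tau^{-3/2}e^{-T\tau}\|f\|$ on its range. For $\tau=\max(\lambda_k,\tau_0)$ this range has dimension at least $k$.
\end{proof}

\section{Interior estimates}\label{sec3}

In Sections \ref{sec3} and \ref{sec4} we fix an arbitrary medium on $Z$. Let $\Hh$ be the space of solutions vanishing on $\Gamma_N$. We also fix finitely many product charts $(x_1,x')$ whose domains are disjoint and cover $Z$ up to a null set. Each is the restriction of a chart to a relatively compact subset. Constants $C$ depend only on the medium and these charts.

In a chart let $a^{jk}=|g|^{1/2}g^{jk}$. Almost everywhere this matrix lies in a fixed compact set $\mathcal A$ of real positive definite matrices. Solutions satisfy
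\begin{equation}\label{local}
\dv(a\nabla u)=\dv f+f_0,\qquad |f|\le C|u|,\quad |f_0|\le C(|u|+|\nabla u|),
\end{equation}
and
\begin{equation}\label{density}
|dx_1|_g^n\,dV_g=\mathsf k(a)\,dx,\qquad \mathsf k(a)=(a^{11})^{n/2}(\det a)^{-1/2}.
\end{equation}

On $E$ there are a measurable complex vector field $X$, of length one in the charts, and a measurable function $b$ such that
\begin{equation}\label{relation}
X\cdot\nabla u+bu=0\quad\text{a.e. on }E,\text{ for every solution }u .
\end{equation}
Indeed, the Gram--Schmidt process gives a measurable nonzero $(b,X)$ that annihilates all $(u_m,\nabla u_m)$. On the set where $X=0$ all $u_m$ vanish. Their gradients then vanish almost everywhere on that set, and any $X$ will do there. The relation passes to all solutions by density.

\subsection{Small balls}
For $x\in\overline\Omega$ let $O_h(x)$ be the intersection of $\Omega$ with the open ball of radius $h$ about $x$.

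\begin{lemma}\label{balls}
For every $\eta>0$ there are $L<\infty$ and $\vartheta>0$ with the following properties, for all small $h$ and all $x\in\overline\Omega$ with $x_1+3h\le T$.
\begin{enumerate}
\item On a subspace of $\Hh$ of codimension at most $L$,
\[
h^{-1}\|u\|_{L^2(O_h)}+\|du\|_{L^2(O_h)}\le\eta\|u\|_{H^1(O_{3h})}.
\]
\item Suppose that $\operatorname{dist}(x,\partial\Omega)>3h$, that $S\subset O_h$, and that $\Vol(S)\le\vartheta\Vol(O_h)$. Then $\|du\|_{L^2(S)}\le\eta\|u\|_{H^1(O_{3h})}$ for all $u\in\Hh$.
\end{enumerate}
\end{lemma}

\begin{proof}
Test the equation with $\zeta^2\overline u$, where $\zeta$ is a cutoff supported in the ball of radius $2h$. This is allowed for either boundary condition on $\partial D$, and it gives $\|du\|_{L^2(O_h)}\le Ch^{-1}\|u\|_{L^2(O_{2h})}$. For small $\rho$, cover $O_{2h}$ by at most $C\rho^{-n}$ sets $O_{\rho h}(y)$ with $\rho h$-separated centres. Require $u$ to have mean zero on each of them. Since $\Omega$ is Lipschitz, the local Poincar\'e inequality gives
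\[
\|u\|_{L^2(O_{\rho h}(y))}\le C\rho h\|du\|_{L^2(O_{C\rho h}(y))}.
\]
Summing, we get $\|u\|_{L^2(O_{2h})}\le C\rho h\|du\|_{L^2(O_{3h})}$. This proves (1).

For (2), apply the higher integrability theorem of Meyers \cite{Mey} to the real and imaginary parts of \eqref{local}, and bound $f$ by the Sobolev inequality. For some $p>2$ depending only on the medium this gives
\[
h^{-n/p}\|du\|_{L^p(O_h)}\le Ch^{-n/2}\|u\|_{H^1(O_{3h})}.
\]
By H\"older's inequality, $\|du\|_{L^2(S)}\le C\vartheta^{1/2-1/p}\|u\|_{H^1(O_{3h})}$.
\end{proof}

\subsection{Constant coefficients}
For $\bar a\in\mathcal A$ and $\xi=(\xi_2,\dots,\xi_n)\in\mathbb R^{n-1}$ put
\[
l(\xi)=\sum_{j\ge2}\frac{\bar a^{1j}\xi_j}{\bar a^{11}},\qquad
p(\xi)=\Big(\sum_{j,k\ge2}\frac{\bar a^{jk}\xi_j\xi_k}{\bar a^{11}}-l(\xi)^2\Big)^{1/2},\qquad
\mu_\pm=-il\pm p .
\]
The functions $e^{\mu_\pm x_1+i\xi\cdot x'}$ solve $\dv(\bar a\nabla v)=0$. The quadratic form $p^2$ is positive definite. By the Schur complement formula its determinant is $\det\bar a/(\bar a^{11})^n$. Therefore
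\begin{equation}\label{ellipsoid}
(2\pi)^{1-n}\,|\{p\le r\}|=\omega\,\mathsf k(\bar a)\,r^{n-1}.
\end{equation}
For a unit vector $\bar X\in\mathbb C^n$ let
\[
m(\xi)=\min_\pm|\bar X_1\mu_\pm(\xi)+i\bar X'\cdot\xi| .
\]
The bars on $\bar a$ and $\bar X$ mark constants and do not denote conjugation.

\begin{lemma}\label{thin}
For every $A\ge2$ there is $\rho\in(0,1)$ such that $|\{p\le A,\ m\le\rho\}|\le1$ for all $\bar a$ and $\bar X$.
\end{lemma}

\begin{proof}
We first show that $\{m=0\}$ is null. This is clear if $\bar X_1=0$. Otherwise $p^2$ agrees on $\{m=0\}$ with the square of a complex linear form. The two polynomials are different, because $p^2$ has rank $n-1\ge2$. So the set is null.

If the lemma failed, there would be convergent sequences of matrices and unit vectors, and numbers $\rho\to0$, for which the sets have measure greater than one. These sets are uniformly bounded, and their upper limit lies in the zero set of the limiting $m$. This contradicts Fatou's lemma.
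\end{proof}

\begin{lemma}\label{mode}
Let $\delta/2\le\delta'\le\delta$ and $\delta p(\xi)\ge1$. Let $v=(c_+e^{\mu_+y}+c_-e^{\mu_-y})e^{i\xi\cdot x'}$, where $y$ is the first coordinate. Then
\begin{align*}
|\xi|\,|c_++c_-|^2&\le Ce^{-2p\delta'}\int_{-\delta'}^{\delta'}|\nabla v|^2\,dy,\\
m^2|\xi|\,|c_++c_-|^2&\le Cp^2\int_{-\delta'}^{\delta'}|\bar X\cdot\nabla v|^2\,dy .
\end{align*}
\end{lemma}

\begin{proof}
For all $d_\pm\in\mathbb C$,
\[
\int_{-\delta'}^{\delta'}|d_+e^{py}+d_-e^{-py}|^2dy\ge\frac{\sinh(2p\delta')-2p\delta'}{p}\big(|d_+|^2+|d_-|^2\big).
\]
Since $2p\delta'\ge1$, the fraction is at least $e^{2p\delta'}/Cp$. Take first $d_\pm=|\xi|c_\pm$, and then $d_\pm=(\bar X_1\mu_\pm+i\bar X'\cdot\xi)c_\pm$. Finally use that $p$ and $|\xi|$ are comparable.
\end{proof}

\section{Counting the solutions that cross a layer}\label{sec4}

Given $\e\in(0,T)$ and a small $\delta>0$, put
\[
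J=\lfloor(T-\e)/\delta\rfloor,\qquad t_j=\e+j\delta,\qquad \|u\|_j=\|u\|_{H^1(\Omega\cap\{x_1<t_j\})}\quad(0\le j\le J).
\]

\begin{proposition}\label{layer}
There are constants $C_0\ge e$ and $C_1$, depending only on the medium, with the following property. Let $\e\in(0,T)$ and $A\ge2$, and let $\delta$ be sufficiently small. Then for every $r\in[1,A]$ there are subspaces $\Hh_j(r)\subset\Hh$, $0\le j<J$, such that
\begin{gather}
\|u\|_j\le C_0e^{-r}\|u\|_{j+1},\qquad u\in\Hh_j(r),\label{decay}\\
\sum_{j=0}^{J-1}\operatorname{codim}\Hh_j(r)\le\delta^{-n}\big(\omega\,\E\,r^{n-1}+C_1\big).\label{count}
\end{gather}
\end{proposition}

The proof occupies this section. It is essential that no constant denoted $C$ depends on $A$. Constants that depend on the choices made before $\delta$ are denoted $C'$.

\subsection{Freezing the coefficients}
Take $\rho$ from Lemma \ref{thin} and put $\eta=\rho e^{-A}/A$. Take $L$ and $\vartheta<1$ from Lemma \ref{balls}. Then choose $\nu>0$ so small that
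\begin{equation}\label{nu}
\nu\le e^{-A},\qquad LA^n\nu/\vartheta\le1 .
\end{equation}

Almost every point of $\Omega$ is a point of approximate continuity of $a$ and a density point of $E$ or of $\Omega\setminus E$. Almost every point of $E$ is also a point of approximate continuity of $X$ and $b$. By Vitali's covering theorem we can therefore find the following:
\begin{itemize}
\item finitely many disjoint closed coordinate cubes $P_i\subset\Omega$, of sides $\ell_i$;
\item slightly smaller concentric open cubes $P_i^-$;
\item a set $S$ that contains $R=\Omega\setminus\bigcup P_i^-$ and has $\Vol(S)\le\nu$.
\end{itemize}
They are chosen so that each cube has a matrix $\bar a_i\in\mathcal A$ with $|a-\bar a_i|\le\eta$ on $P_i\setminus S$, and is of one of two types. A \emph{visible} cube satisfies $(P_i\setminus S)\cap E=\emptyset$. A \emph{hidden} cube satisfies $P_i\setminus S\subset E$, and on $P_i\setminus S$ we have $|b|\le C'$ and $|X-\bar X_i|\le\eta$ for a constant unit vector $\bar X_i$.

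Fix $\chi_i\in C_c^\infty(P_i^{\rm int};[0,1])$ equal to one on $P_i^-$. Let $p_i$ and $m_i$ be the functions of Section \ref{sec3} for $\bar a_i$ and $\bar X_i$. Define compact sets of frequencies
\[
\Xi_i(r)=\begin{cases}\{p_i\le r\},&P_i\text{ visible},\\ \{p_i\le1\}\cup\{p_i\le A,\ m_i\le\rho\},&P_i\text{ hidden}.\end{cases}
\]
By \eqref{density}, the sum of $\mathsf k(\bar a_i)\ell_i^n$ over the visible cubes is at most $\E+C(\eta+\nu)$. For hidden cubes $|\Xi_i(r)|\le C$. Since $A^{n-1}(\eta+\nu)\le C$, formula \eqref{ellipsoid} gives
\begin{equation}\label{phase}
(2\pi)^{1-n}\sum_i\ell_i^n\,|\Xi_i(r)|\le\omega\,\E\,r^{n-1}+C,\qquad 1\le r\le A .
\end{equation}

\subsection{Conditions on the exceptional set}
Put $h=\delta/4A$ and $\delta'=\delta-4h=\delta(1-1/A)$. Let
\[
\Sigma_j=\{|x_1-t_j|<\delta'\}.
\]
Cover $\Omega$ by the sets $O_h(x)$, with $x$ in a maximal $h$-separated subset of $\overline\Omega$. The sets $O_{3h}(x)$ have bounded overlap. If $O_h(x)$ meets $\Sigma_j$, then $x_1+3h<t_{j+1}$.

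Call $O_h(x)$ \emph{bad} if it meets $R$, or if $\Vol(S\cap O_h(x))>\vartheta\Vol(O_h(x))$. We have $\Vol(\overline R)=\Vol(R)\le\nu$. So for small $\delta$ there are at most $Ch^{-n}\nu/\vartheta$ bad sets. The other sets lie in $\bigcup P_i^-$, at a fixed distance from $\partial\Omega$.

Fix $j$. For every bad set meeting $\Sigma_j$, impose on $u\in\Hh$ the conditions of Lemma \ref{balls}(1). Apply Lemma \ref{balls}(2) to the other sets meeting $\Sigma_j$. Summing gives
\begin{equation}\label{exceptional}
\|du\|_{L^2(S\cap\Sigma_j)}+\delta^{-1}\|u\|_{L^2(R\cap\Sigma_j)}\le C\eta\|u\|_{j+1}.
\end{equation}
Each $O_h(x)$ meets at most three layers. By \eqref{nu}, the number of conditions imposed, summed over $j$, is at most $C\delta^{-n}$.

\subsection{Conditions on the cubes}
Consider the cubes that meet $\Sigma_j$. Each can be prolonged inside $\Omega$ by a fixed length in the direction of decreasing $x_1$. The Sobolev inequality in the variable $x_1$ therefore gives
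\begin{equation}\label{L2}
\|u\|_{L^2(P_i\cap\Sigma_j)}\le C'\delta^{1/2}\|u\|_{j+1}.
\end{equation}
Put $y=x_1-t_j$, and regard $v_i=\chi_iu$ as a function on the periodic strip
\[
(-\delta',\delta')\times(\mathbb R/\ell_i\mathbb Z)^{n-1}.
\]
In this subsection, norms without subscript are $L^2$ norms on the strip. By \eqref{local},
\[
\dv(\bar a_i\nabla v_i)=\dv f_i+f_{i,0},
\]
where $f_i$ and $f_{i,0}$ are supported in $P_i$ and
\[
|f_i|\le C(\eta+1_S)|\nabla u|+C'|u|,\qquad |f_{i,0}|\le C'(|u|+|\nabla u|).
\]
If $P_i$ is hidden, then by \eqref{relation} the function $|\bar X_i\cdot\nabla v_i|$ obeys the same bound as $|f_i|$.

Let $v_i^\sharp$ solve the same equation as $v_i$, with zero values at $y=\pm\delta'$. The energy and Poincar\'e inequalities give
\[
\delta^{-1}\|v_i^\sharp\|+\|\nabla v_i^\sharp\|\le C(\|f_i\|+\delta\|f_{i,0}\|).
\]
Put $v_i^\flat=v_i-v_i^\sharp$. The cubes are disjoint, and their number does not depend on $\delta$. Hence \eqref{exceptional} and \eqref{L2} yield, for small $\delta$,
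\begin{equation}\label{split}
\begin{gathered}
\sum_i\big(\delta^{-2}\|v_i^\sharp\|^2+\|\nabla v_i^\sharp\|^2\big)+\sum_{P_i\text{ hidden}}\|\bar X_i\cdot\nabla v_i^\flat\|^2\le C\eta^2\|u\|_{j+1}^2,\\
\sum_i\|\nabla v_i^\flat\|^2\le C\|u\|_{j+1}^2 .
\end{gathered}
\end{equation}

Expand the trace of $v_i^\flat$ at $y=0$ as $\sum_\xi\alpha_i(\xi)e^{i\xi\cdot x'}$, with $\xi\in(2\pi/\ell_i)\mathbb Z^{n-1}$. The coefficients are linear in $u$. We impose the conditions
\begin{equation}\label{fourier}
\alpha_i(\xi)=0\qquad\text{whenever }\delta\xi\in\Xi_i(r).
\end{equation}
For one cube and one layer their number is at most
\[
(\ell_i/2\pi\delta)^{n-1}\big(|\Xi_i(r)|+o(1)\big)\qquad(\delta\to0),
\]
uniformly for $r\in[1,A]$. A cube meets at most $\ell_i/\delta+3$ layers. By \eqref{phase}, the total number of conditions \eqref{fourier} is at most $\delta^{-n}(\omega\E r^{n-1}+C)$.

Since $\dv(\bar a_i\nabla v_i^\flat)=0$, Lemma \ref{mode} applies to each remaining mode of $v_i^\flat$. If $\delta p_i(\xi)>r$, then $p_i\delta'\ge r-1$, and we use the first inequality of the lemma. Otherwise the cube is hidden, $1<\delta p_i(\xi)\le A$ and $\delta m_i(\xi)>\rho$. Then $p_i/m_i\le A/\rho$, and we use the second inequality. By Parseval's identity and \eqref{split},
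\[
\sum_i\ell_i^{n-1}\sum_\xi|\xi|\,|\alpha_i(\xi)|^2\le C\big(e^{-2r}+A^2\eta^2/\rho^2\big)\|u\|_{j+1}^2\le Ce^{-2r}\|u\|_{j+1}^2 .
\]
Define $z_i=\sum_\xi\alpha_i(\xi)e^{-|\xi||y|}e^{i\xi\cdot x'}$. It has the same trace at $y=0$ as $v_i^\flat$. All its frequencies satisfy $|\xi|\ge1/C\delta$, so
\begin{equation}\label{z}
\sum_i\big(\delta^{-2}\|z_i\|^2+\|\nabla z_i\|^2\big)\le Ce^{-2r}\|u\|_{j+1}^2 .
\end{equation}

\subsection{The estimate behind the layer}
Fix $\theta\in C_c^\infty((-1,1))$ with $\theta(0)=1$, and set
\[
\tilde u=\theta(y/\delta')\Big[\Big(1-\sum_i\chi_i^2\Big)u+\sum_i\chi_i(z_i+v_i^\sharp)\Big]\in\mathcal V .
\]
At $y=0$ we have $z_i+v_i^\sharp=\chi_iu$, so $\tilde u=u$ there. The function $1-\sum\chi_i^2$ vanishes outside $R$, and $|\nabla\chi_i|\le\delta^{-1}$ for small $\delta$. Thus \eqref{exceptional}, \eqref{split} and \eqref{z} imply
\[
\|\tilde u\|_{H^1(\Omega)}\le Ce^{-r}\|u\|_{j+1}.
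\]

Let $w=u-\tilde u$ for $x_1<t_j$, and $w=0$ elsewhere. Then $w\in\mathcal V$ vanishes on $\partial Z$, so $Q(u,\overline w)=0$. It follows that $Q(w,\overline w)=-Q(\tilde u,\overline w)$.

By G\aa rding's inequality and Rellich's theorem, there is a fixed subspace of $\mathcal V$ of finite codimension on which $\|w\|_{H^1}^2\le C\operatorname{Re}Q(w,\overline w)$. We require $w$ to lie in it. These are linear conditions on $u$, and their number summed over $j$ is $O(\delta^{-1})$. Under them, $\|w\|_{H^1}\le C\|\tilde u\|_{H^1}$, and hence $\|u\|_j\le Ce^{-r}\|u\|_{j+1}$.

Let $\Hh_j(r)$ be the subspace defined by the three groups of conditions. We have just proved \eqref{decay}, and the three counts add up to \eqref{count}. This proves Proposition \ref{layer}.\qed

\section{Determinant inequality}\label{sec5}

\begin{proof}[Proof of Theorem \ref{cylinder}]
Take $\e$ so small that $D$ does not meet $\{x_1\le\e\}$. Let $u\in\Hh$ have trace $f$ on $\Gamma_D$. Using test functions supported in $\{x_1<\e\}$, and well-posedness, we get
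\begin{equation}\label{ends}
\|\T f\|_{H^{-1/2}}\le C_\e\|u\|_0,\qquad \|u\|_J\le C\|f\|_{H^{1/2}} .
\end{equation}
Caccioppoli's inequality gives $\|u\|_0\le C_\e\|u\|_{L^2(\Omega)}$, so $\T$ is compact. If $\T$ has finite rank, then $\Rr(\T)=\infty$ and \eqref{ineq} is trivial. Otherwise let $Y\subset\Hh$ consist of the solutions whose traces lie in the span of the first $d$ singular vectors of $\T$. By \eqref{ends}, each $\|\cdot\|_j$ is a Hilbert norm on the $d$-dimensional space $Y$.

Let $\sigma_{j,1},\dots,\sigma_{j,d}\le1$ be the singular values of the identity map from $(Y,\|\cdot\|_{j+1})$ to $(Y,\|\cdot\|_j)$. Determinants are multiplicative, so \eqref{ends} gives
\[
\sum_{k\le d}\log s_k(\T)\le C_\e d+\sum_{j<J}\sum_{k\le d}\log\sigma_{j,k}.
\]
Let $n_j(r)$ be the number of $k$ with $\sigma_{j,k}>C_0e^{-r}$. It vanishes for $r\le1$. For $1\le r\le A$ it is at most $\operatorname{codim}\Hh_j(r)$, by \eqref{decay}. Moreover
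\[
\sum_{k\le d}\log\frac{\sigma_{j,k}}{C_0e^{-A}}\le\sum_{k\le d}\log^+\frac{\sigma_{j,k}}{C_0e^{-A}}=\int_1^An_j(r)\,dr .
\]
Summing over $j$ and using \eqref{count}, we obtain
\[
\sum_{k\le d}\log\frac1{s_k(\T)}\ge Jd(A-\log C_0)-\delta^{-n}\Big(\frac{\omega\E A^n}n+C_1A\Big)-C_\e d .
\]
Fix $\beta>0$, take $\delta=A\beta^{-1}d^{-1/(n-1)}$, and let $d\to\infty$. This gives
\[
\frac{n-1}n\,\Rr(\T)\ge(T-\e)\beta\Big(1-\frac{\log C_0}A\Big)-\beta^n\Big(\frac{\omega\E}n+C_1A^{1-n}\Big).
\]
Now let $A\to\infty$ and $\e\to0$. The right side tends to $T\beta-\omega\E\beta^n/n$. If $\E=0$, this forces $\Rr(\T)=\infty$. Otherwise choose $\beta^{n-1}=T/\omega\E$. Then $\Rr(\T)\ge T\beta>0$, which is \eqref{ineq}.

For a regular medium, Proposition \ref{lower} and \eqref{weyl} give $\Rr(\T)\le T(\omega|N|)^{-1/(n-1)}$. So the right side of \eqref{ineq} is at least $T|N|=\Vol(Z)$. The left side is at most $\Vol(Z)$ by \eqref{iso}.
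\end{proof}

\section{Detecting the hidden region}\label{sec6}

\subsection{Proof of Theorem \ref{main}}
Extend the conformal factor of the first medium to a positive Lipschitz function $c$ on $Z$. Extend both media to $Z$ by putting $g=c\tilde g$, $B=0$ and $q=\Theta$ on $Z\setminus M$, where $\Theta>0$ is a constant.

For large $\Theta$ both extended Dirichlet problems are well posed. If not, for one of the media and a sequence $\Theta\to\infty$ there are solutions $u_\Theta$ that vanish on $\partial Z$ and have $\|u_\Theta\|_{L^2}=1$. G\aa rding's inequality gives
\[
\|u_\Theta\|_{H^1}^2+\Theta\|u_\Theta\|_{L^2(Z\setminus M)}^2\le C .
\]
A subsequence converges weakly in $H^1$ and strongly in $L^2$. The limit is a nonzero solution in $M$ that vanishes on $\partial M$, contrary to our standing assumption. Fix such a $\Theta$, and let $\T_1$ and $\T_2$ be the partial data of the extended media.

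Let $u_j$ be the solution for the $j$th extended medium with traces $f$ on $\Gamma_D$ and $0$ on $\Gamma_N$. Let $v_1$ solve the transposed equation of the first medium, with traces $0$ on $\Gamma_D$ and $f'$ on $\Gamma_N$. Let $u_*$ equal $u_2$ outside $M$ and solve the first equation inside $M$, with the same trace on $\partial M$. Since $u_*-u_1$ vanishes on $\partial Z$,
\[
\langle\T_1f,f'\rangle=Q_1(u_1,v_1)=Q_1(u_*,v_1)=Q_{Z\setminus M}(u_2,v_1)+\langle\Lambda_1(u_2|_{\partial M}),v_1|_{\partial M}\rangle .
\]
Here $Q_{Z\setminus M}$ is the common exterior part of the two forms. The last expression, with $\Lambda_2$ in place of $\Lambda_1$, equals $\langle\T_2f,f'\rangle$. Thus $\T_2-\T_1$ is the composition of $\Lambda_2-\Lambda_1$ with two bounded operators, and
\begin{equation}\label{compare}
s_j(\T_2)\ge s_{j+k}(\T_1)-Cs_k(\Lambda_2-\Lambda_1),\qquad j,k\ge1 .
\end{equation}

Suppose that \eqref{visible} fails for every $C$. Then for each integer $i\ge1$ there is $k_i$ with
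\[
s_{k_i}(\Lambda_2-\Lambda_1)<\exp\big(-i\,k_i^{1/(n-1)}\big).
\]
Put $d_i=\lceil\sqrt i\,\rceil k_i$. Then $d_i\to\infty$ and $k_i=o(d_i)$. By \eqref{weyl}, $\lambda_{d_i+k_i}=o(i\,k_i^{1/(n-1)})$. For large $i$ and all $j\le d_i$, Proposition \ref{lower} and \eqref{compare} therefore give
\[
s_j(\T_2)\ge\tfrac12c_0(1+\lambda_{j+k_i})^{-3/2}e^{-T\lambda_{j+k_i}} .
\]
Sum the logarithms over $j\le d_i$ and use \eqref{weyl} again. We find $\Rr(\T_2)\le T(\omega|N|)^{-1/(n-1)}$. By Theorem \ref{cylinder}, the visible volume of the second extended medium is at least $\Vol(Z)$.

Solutions on $Z$ restrict to solutions on $M$, so the hidden set of the extended medium contains $E_2$ up to a null set. Its visible volume is therefore at most $\Vol(Z\setminus M)+\E_2$. Hence $\E_2\ge\Vol(M)$, contrary to the hypothesis.\qed

\subsection{Isotropic media}
We prove Corollary \ref{nocloak}. Theorem \ref{main} and \eqref{iso} give $\Vol(D_2\cup E_2)=0$. Since $D_2$ is open, it is empty. Replacing each $B_j$ by $-B_j$ transposes both Dirichlet to Neumann maps. So the hidden set of the transposed second medium is null as well.

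Let $W\subset M$ be measurable, and let $\varrho$ be bounded, real and zero outside $W$. Changing the conductivity by the factor $1+t\varrho$ adds
\[
t\int_W\varrho\,\langle d_{B_2}u,d_{-B_2}v\rangle_{g_2}\,dV_{g_2}
\]
to the form $Q_2(u,v)$. The derivative of $\Lambda_2$ at $t=0$ is this integral, evaluated on a solution $u$ and a solution $v$ of the transposed equation. Suppose that $\Lambda_2$ is unchanged for all such $\varrho$ and all small $t$. Then $\langle d_{B_2}u,d_{-B_2}v\rangle_{g_2}=0$ almost everywhere on $W$, for all $u$ and $v$. At almost every point, however, both the covectors $d_{B_2}u$ and the covectors $d_{-B_2}v$ span the complexified cotangent space. Hence $W$ is null. For changes of $q_2$ the argument is the same, with $uv$ in place of the scalar product.\qed

\subsection{Anisotropic media}
We prove Corollary \ref{aniso}. Under the hypothesis of (1), formula \eqref{density} in a $\tilde g$-orthonormal frame gives $|dx_1|_{g_2}^n\,dV_{g_2}\le K^{(n-1)/2}\,dV_{\tilde g}$. The claim follows from $\E_2\ge\Vol(M)$.

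For (2), normalize $\det\mathsf A_j=1$. Let $\zeta\in\mathbb R^n$ satisfy $\mathsf A_1\zeta\cdot\zeta=1$. Take $\tilde g=\mathsf A_1^{-1}$, let $x_1$ be $\zeta\cdot x$ plus a constant, and let $N$ be a large flat torus. The first medium is then regular. The inequality $\E_2\ge\Vol(M)$ gives $(\mathsf A_2\zeta\cdot\zeta)^{n/2}\ge1$. Since $\zeta$ is arbitrary, $\mathsf A_2\ge\mathsf A_1$. The determinants are equal, so $\mathsf A_2=\mathsf A_1$.\qed

\begin{thebibliography}{99}

\bibitem{ARS} G. Alessandrini, E. Rosset and J. K. Seo, Optimal size estimates for the inverse conductivity problem with one measurement, \emph{Proc. Amer. Math. Soc.}, \textbf{128} (2000), 53--64.

\bibitem{AKLL} H. Ammari, H. Kang, H. Lee and M. Lim, Enhancement of near cloaking using generalized polarization tensors vanishing structures. Part I: The conductivity problem, \emph{Comm. Math. Phys.}, \textbf{317} (2013), 253--266.

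\bibitem{ALP} K. Astala, M. Lassas and L. P\"aiv\"arinta, The borderlines of invisibility and visibility in Calder\'on's inverse problem, \emph{Anal. PDE}, \textbf{9} (2016), 43--98.

\bibitem{AP} K. Astala and L. P\"aiv\"arinta, Calder\'on's inverse conductivity problem in the plane, \emph{Ann. of Math. (2)}, \textbf{163} (2006), 265--299.

\bibitem{BL} I. Babu\v ska and R. Lipton, Optimal local approximation spaces for generalized finite element methods with application to multiscale problems, \emph{Multiscale Model. Simul.}, \textbf{9} (2011), 373--406.

\bibitem{Bha} S. Bhattacharyya, An inverse problem for the magnetic Schr\"odinger operator on Riemannian manifolds from partial boundary data, \emph{Inverse Probl. Imaging}, \textbf{12} (2018), no.~3.

\bibitem{Cal} A. P. Calder\'on, On an inverse boundary value problem, in \emph{Seminar on Numerical Analysis and its Applications to Continuum Physics}, Soc. Brasil. Mat., Rio de Janeiro, 1980, 65--73.

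\bibitem{CR} P. Caro and K. M. Rogers, Global uniqueness for the Calder\'on problem with Lipschitz conductivities, \emph{Forum Math. Pi}, \textbf{4} (2016), e2.

\bibitem{CFKU} C. I. C\^arstea, A. Feizmohammadi, K. Krupchyk and G. Uhlmann, The anisotropic Calder\'on problem and its linearizations from local boundary measurements, arXiv:2612.32591.

\bibitem{CJLT} L. Chen, Y. Jiang, H. Liu and L. Tao, Sharp nonuniqueness for Calder\'on's problem below $W^{1,2}$, arXiv:2612.48640.

\bibitem{Chu} F. J. Chung, A partial data result for the magnetic Schr\"odinger inverse problem, \emph{Anal. PDE}, \textbf{7} (2014), 117--157.

\bibitem{CM} T. H. Colding and W. P. Minicozzi II, Weyl type bounds for harmonic functions, \emph{Invent. Math.}, \textbf{131} (1998), 257--298.

\bibitem{DKN} T. Daud\'e, N. Kamran and F. Nicoleau, Non-uniqueness results for the anisotropic Calder\'on problem with data measured on disjoint sets, \emph{Ann. Inst. Fourier}, \textbf{69} (2019), 119--170.

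\bibitem{DKSU} D. Dos Santos Ferreira, C. E. Kenig, M. Salo and G. Uhlmann, Limiting Carleman weights and anisotropic inverse problems, \emph{Invent. Math.}, \textbf{178} (2009), 119--171.

\bibitem{GKLU} A. Greenleaf, Y. Kurylev, M. Lassas and G. Uhlmann, Isotropic transformation optics: approximate acoustic and quantum cloaking, \emph{New J. Phys.}, \textbf{10} (2008), 115024.

\bibitem{GLU} A. Greenleaf, M. Lassas and G. Uhlmann, On nonuniqueness for Calder\'on's inverse problem, \emph{Math. Res. Lett.}, \textbf{10} (2003), 685--693.

\bibitem{KS} C. E. Kenig and M. Salo, The Calder\'on problem with partial data on manifolds and applications, \emph{Anal. PDE}, \textbf{6} (2013), 2003--2048.

\bibitem{KSU} C. E. Kenig, J. Sj\"ostrand and G. Uhlmann, The Calder\'on problem with partial data, \emph{Ann. of Math. (2)}, \textbf{165} (2007), 567--591.

\bibitem{KU} K. Krupchyk and G. Uhlmann, Inverse problems for magnetic Schr\"odinger operators in transversally anisotropic geometries, \emph{Comm. Math. Phys.}, \textbf{361} (2018), 525--582.

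\bibitem{LW} P. Li and J. Wang, Counting dimensions of $L$-harmonic functions, \emph{Ann. of Math. (2)}, \textbf{152} (2000), 645--658.

\bibitem{Mey} N. G. Meyers, An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations, \emph{Ann. Scuola Norm. Sup. Pisa (3)}, \textbf{17} (1963), 189--206.

\bibitem{OA1} OpenAI, Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch, preprint, 2026, github.com/openai/math.

\bibitem{OA2} OpenAI, Nonuniqueness for bounded measurable scalar conductivities in three dimensions, preprint, 2026, github.com/openai/math.

\bibitem{SU} J. Sylvester and G. Uhlmann, A global uniqueness theorem for an inverse boundary value problem, \emph{Ann. of Math. (2)}, \textbf{125} (1987), 153--169.

\bibitem{Wid} H. Widom, Rational approximation and $n$-dimensional diameter, \emph{J. Approx. Theory}, \textbf{5} (1972), 343--361.

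\end{thebibliography}
\end{document}
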